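# Datalog Duals, and the Undecidability of Graph Multiplicativity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A graph $K$ is multiplicative if a product $G\times H$ maps homomorphically to $K$ only when $G$ or $H$ does. Hedetniemi's conjecture asserted that complete graphs are multiplicative, and the problem of determining which graphs are multiplicative dates from 1988. We show that it has no effective solution: multiplicativity is undecidable, already for connected 3-colourable graphs. The proof writes the control of a counter machine as a Datalog program and uses the right-adjoint of this program to turn it into a finite graph. We also obtain a structure theorem for homomorphisms from products into graphs built from non-positively curved square complexes.

**Keywords.** Multiplicative graphs, Datalog, Adjoints, Homomorphism dualities, Undecidability

## 1 Introduction

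A finite undirected graph $K$ is *multiplicative* if, for all finite graphs $G$ and $H$, the existence of a homomorphism $G\times H\to K$ implies $G\to K$ or $H\to K$.

**Example 1.1.** The triangle $K_3$ is multiplicative [6]. Its product with the Grötzsch graph is not, because neither factor maps to the other. Multiplicativity of $K_n$ is Hedetniemi's conjecture for $n$ colours. It fails for large $n$ [17], and already for $n=4$ [20].

The problem of characterizing the multiplicative graphs goes back to Häggkvist, Hell, Miller and Neumann-Lara [9], and it has outlived Hedetniemi's conjecture (see [5] for a recent account). We show that no characterization can be checkable by an algorithm.

**Theorem 1.2.** *Deciding whether a given finite graph is multiplicative is $\Pi^0_1$-complete. For each odd $N\ge 9$, this holds already for connected graphs that map to the cycle $C_N$.*

Our starting point is an idea of ten Cate, Dalmau and Opršal [2]. To obtain a finite target with a prescribed infinite family of obstructions, one writes the family as a Datalog program and evaluates the right-adjoint of the program. We apply this to the instruction sequences of a counter machine. An obstruction cannot check the counters by itself, but the product of two obstructions contains a grid, on which they can be checked.

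**Contribution 1 (Sections 3 and 4).** We give a fixed deterministic set of tiles for which it is undecidable whether two Datalog programs accept trees that span a tileable grid. Right-adjoints give finite targets for the graphs that these programs reject.

The main difficulty is to prove multiplicativity when no tiling exists. In the language of [2], $K$ is multiplicative when the product functor has a generalized right-adjoint at $K$ with value $\{(K,\mathbf 1),(\mathbf 1,K)\}$, where $\mathbf 1$ is a looped vertex. The results of [2] do not cover the product functor, so we control this adjoint geometrically.

**Contribution 2 (Sections 5 and 6).** We associate a graph $Z$ with every deterministic tile system. We show that if a product of connected graphs maps to $Z$, then one factor maps to $Z$ or to a fixed odd cycle, or else the two factors map to subdivisions of a locally tileable pair.

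**Contribution 3 (Section 7).** We combine the Datalog duals with the graph $Z$ to prove Theorem 1.2. It follows that smallest counterexamples to multiplicativity have no computable size bound.

**Related Work.** The known multiplicative graphs include cycles [6, 9], circular cliques $K_{p/q}$ with $p/q<4$ [19], square-free graphs [22], and graphs in which each edge lies in at most one square [21]. Adjoint functors produce further examples from known ones [8]. On the negative side there are [17, 20] and the recent work on the weak Hedetniemi conjecture [15]. We know of no earlier undecidability result for multiplicativity.

The closest earlier work is that of Wrochna [22]. Our analysis of two commuting subgroups of a fundamental group follows his, but his groups are free, whereas ours contain direct products. The correspondence between four-way deterministic tiles and non-positive curvature appears in [11]. Lukkarila [12] proved that tiling the plane with such tiles is undecidable. We need finite rectangles, for which we give a direct proof. It uses automata that multiply by a rational function, as in [18]. Finite duals of regular families of trees were also constructed in [7].

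## 2 Preliminaries

**Graphs, Products, Subdivisions.** Graphs are undirected and have no loops or multiple edges. They are finite, except for covering spaces and the graphs derived from them. The product $G\times H$ has vertex set $V(G)\times V(H)$, and two pairs are adjacent if they are adjacent in both coordinates.

We fix an odd integer $N\ge 9$. The graph $G^{1/N}$ is obtained from $G$ by replacing each edge with a path of length $N$. Note that $G^{1/N}\to C_N$.

**Lemma 2.1** (cf. [10])**.** *$G^{1/N}\to H^{1/N}$ if and only if $G\to H$.*

The graph $G^+$ has vertex set $V(G)\times\{0,1\}$. Its edges are $(x,0)(x',0)$ for $xx'\in E(G)$, and $(x,0)(x,1)$ for $x\in V(G)$. If $G$ has no isolated vertices, then $G^+\to G$.

**Labelled Graphs.** A *graph over* $G_0$ is a graph with a homomorphism to $G_0$, whose values we call *labels*. Homomorphisms between graphs over $G_0$ must preserve labels. We view such a graph as a database instance with a symmetric relation $E$ and a unary relation $\mathit{Lab}_x$ for each $x\in V(G_0)$.

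## 3 Datalog Duals

**Definition 3.1 (Tree program).** A *tree program* over $G_0$ is a Datalog program with unary auxiliary relations and a zero-ary output relation $\mathit{Ans}$. Each rule body consists either of unary atoms on a single variable, or of one atom $E(u,v)$, with $u,v$ distinct, and unary atoms on $u$ and $v$. The program *accepts* a graph over $G_0$ if it derives $\mathit{Ans}$ on it.

Tree programs are connected TAM Datalog programs in the sense of [2]. If a tree program accepts $G$, then unfolding a derivation gives a finite labelled tree $U\to G$ that it also accepts.

**Example 3.2.** Take a finite automaton over the alphabet $V(G_0)$. For each transition $(q,x,q')$, write the rule
$$R_{q'}(v)\ \text{:-}\ R_q(u),\,E(u,v),\,\mathit{Lab}_x(v),$$
and also $R_{q'}(v)\ \text{:-}\ \mathit{Lab}_x(v)$ if $q$ is initial. For each final state $q$, add $\mathit{Ans}\ \text{:-}\ R_q(u)$. This program accepts $G$ iff the labels along some walk in $G$ spell a word accepted by the automaton.

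The next statement is the duality construction of [2], that is, the value of the right-adjoint at the empty instance, specialized to our setting.

**Proposition 3.3** ([2])**.** *From a tree program $P$ over $G_0$ one can compute a finite graph $D_P$ over $G_0$ such that, for every graph $G$ over $G_0$, we have $G\to D_P$ iff $P$ does not accept $G$.*

*Proof.* Read $\mathit{Ans}$ as false. The vertices of $D_P$ are the pairs $(x,S)$, with $x$ a label and $S$ a set of auxiliary relations, such that the one-vertex instance they describe satisfies all rules. Two vertices are adjacent if their labels are adjacent and the one-edge instance they describe satisfies all rules. A homomorphism $G\to D_P$ is then the same as an interpretation of the auxiliary relations on $G$ that satisfies all rules. Such an interpretation exists iff $P$ does not derive $\mathit{Ans}$. ∎

## 4 Tile Systems

A pair of edges $e=xx'$ and $e'=yy'$ spans a square, with *horizontal sides* $(e,y),(e,y')$ and *vertical sides* $(x,e'),(x',e')$.

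**Definition 4.1 (Tile system).** A *tile system* $\mathcal T$ over $(G_0,H_0)$ consists of a finite set of colours, containing a colour $0$, and a set of *tiles* over each pair $(e,e')\in E(G_0)\times E(H_0)$. A tile is a colouring of the four sides of the square. The system is *deterministic* if two tiles over the same pair are equal whenever they agree on one horizontal side and one vertical side.

Let $G$ and $H$ be graphs over $G_0$ and $H_0$, respectively. A *tiling* of $(G,H)$ is a colouring of $(E(G)\times V(H))\cup(V(G)\times E(H))$ in which every square is coloured as a tile over its labels. Tilings pull back along homomorphisms. The pair $(G,H)$ is *locally tileable* if $(U,U')$ has a tiling for all finite labelled trees $U\to G$ and $U'\to H$.

**Definition 4.2 (Solution).** Let $P$ and $Q$ be tree programs over $G_0$ and $H_0$. A *solution* of $(\mathcal T,P,Q)$ is a tileable pair of finite labelled trees $(U,U')$ such that $P$ accepts $U$ and $Q$ accepts $U'$.

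**Theorem 4.3.** *There are a deterministic tile system $\mathcal T$ and a tree program $P$ such that it is $\Sigma^0_1$-hard to decide, given $Q$, whether $(\mathcal T,P,Q)$ has a solution.*

The proof, given in the appendix, stores each counter as the multiplicity of the root $-1$ of a polynomial over $\mathbb F_3$.

## 5 Intermezzo: Square Complexes

A *VH complex* is a square complex whose edges are divided into horizontal and vertical ones, alternating around each square. It is *non-positively curved* if its vertex links, which are bipartite, have no multiple edges.

Let $X$ be a finite connected non-positively curved VH complex, with universal cover $\tilde X$ and deck group $\Gamma$. Then $\tilde X$ is a CAT(0) cube complex. Collapsing it in the vertical direction gives a tree $T_1$, whose edges are the hyperplanes dual to horizontal edges. Collapsing it in the horizontal direction gives a tree $T_2$. We write $T_1\square T_2$ for their product as a square complex.

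**Fact 5.1** ([1, 3, 16])**.**

1. *The natural $\Gamma$-equivariant map $\tilde X\to T_1\square T_2$ identifies $\tilde X$ with a subcomplex, and preserves distances in the 1-skeleta.*
2. *The 1-skeleton of $\tilde X$ is a median graph. Hence its vertex set is closed under coordinatewise medians of triples.*
3. *Edges $e$ of $T_1$ and $e'$ of $T_2$ divide $V(T_1)\times V(T_2)$ into four quadrants. If $\tilde X$ meets all four, then it contains the square $e\square e'$.*
4. *Every non-identity element of $\Gamma$ has unbounded orbits.*

Now let $\mathcal T$ be a deterministic tile system over connected graphs $G_0,H_0$, each with at least one edge. Let $X$ have vertex set $V(G_0)\times V(H_0)$, one edge of each colour for each side $(e,y)$ or $(x,e')$, and one square for each tile. Determinism says exactly that $X$ is non-positively curved. The trees have $\Gamma$-invariant labellings $T_1\to G_0$ and $T_2\to H_0$. In particular, no element of $\Gamma$ exchanges the ends of an edge in either tree.

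Let $Y$ be obtained from $X$ by cutting each edge into $N$ edges and each square into $N\times N$ squares. Fact 5.1 also applies to $Y$, whose trees are $T_1^{1/N}$ and $T_2^{1/N}$.

**Definition 5.2 (The graph of a tile system).** The graph $Z(\mathcal T)$ has vertex set $V(Y)\times\{0,1\}^2$. Vertices $(v,\alpha,\beta)$ and $(v',\alpha',\beta')$ are adjacent if $Y$ has a path from $v$ to $v'$, with at most one horizontal and at most one vertical edge, such that:

- $\alpha=\alpha'=0$ if the path has a horizontal edge, and $\alpha\ne\alpha'$ otherwise;
- $\beta=\beta'=0$ if the path has a vertical edge, and $\beta\ne\beta'$ otherwise.

**Lemma 5.3.** *Let $Z=Z(\mathcal T)$.*

1. *$Z\to G_0^{1/N}$ and $Z\to H_0^{1/N}$. In particular, $Z$ has no loops.*
2. *If $(G,H)$ has a tiling, then $G^{1/N}\times H^{1/N}\to Z$.*
3. *If $v,v'$ are opposite corners of a square of $X$, then $Z$ has a walk of length $N$ from $(v,0,0)$ to $(v',0,0)$.*
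4. *If $G_0$ is not bipartite, then $Z$ is connected.*

## 6 Splitting Products

By Lemma 5.3(2), tilings give homomorphisms from products to $Z(\mathcal T)$. The next theorem is a partial converse.

**Theorem 6.1.** *Let $\mathcal T$ be as in Section 5. Let $G$ and $H$ be connected non-bipartite graphs with $G\times H\to Z(\mathcal T)$. Then, possibly after exchanging $G$ and $H$, one of the following holds:*

1. *$G\to Z(\mathcal T)$;*
2. *$G\to C_{3N}$;*
3. *$G\to (G')^{1/N}$ and $H\to (H')^{1/N}$ for some locally tileable pair $(G',H')$.*

In the proof, the even closed walks of $G$ and of $H$ give two commuting subgroups of $\Gamma$. If one of them is trivial, a majority vote along an odd cycle gives (1). If both translate along the same tree, we obtain (2). Otherwise they span a product of two trees inside $\tilde X$, which gives (3).

## 7 Application: Multiplicative Graphs

We enlarge a tile system so that its graph contains encoded copies of $D_P$ and $D_Q$. By duality, one member of each locally tileable pair then maps to one of these copies, unless the pair yields a solution.

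**Theorem 7.1.** *From a deterministic tile system $\mathcal T$ and tree programs $P,Q$, one can compute a connected graph $K\to C_N$ such that the following are equivalent:*

1. *$K$ is multiplicative;*
2. *$(\mathcal T,P,Q)$ has no solution.*

*Proof of Theorem 1.2.* The non-multiplicative graphs are recursively enumerable, since one can search for $G$ and $H$. Hardness follows from Theorems 4.3 and 7.1. ∎

The machine being simulated enters $K$ only through the dual $D_Q$.

**Corollary 7.2.** *For every computable function $f$ there is a non-multiplicative graph $K$ such that, in every pair $G,H$ witnessing this, both graphs have more than $f(|V(K)|)$ vertices.*

*Proof.* The exponential graph $K^H$ satisfies $G\times H\to K$ iff $G\to K^H$. Hence $H$ belongs to a witnessing pair iff $H\not\to K$ and $K^H\not\to K$, which is decidable. A computable bound on the smaller witness would therefore decide multiplicativity. ∎

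**Corollary 7.3.** *If ZFC is consistent, then some finite graph is multiplicative, but not provably so in ZFC.*

*Proof.* Every true instance of non-multiplicativity is provable. If the same held for multiplicativity, a search through all proofs would decide it. ∎

## 8 Conclusion

We showed that the multiplicative graphs do not form a decidable class. Right-adjoints of Datalog programs supplied finite targets with prescribed obstructions, and non-positive curvature controlled the homomorphisms from products.

Three questions remain: (i) whether multiplicativity is undecidable in the category of digraphs, where our proof does not apply; (ii) whether it is decidable for the duals of TAM Datalog programs over arbitrary schemas; (iii) whether it is decidable for planar graphs.

## A More preliminaries

**Proof of Lemma 2.1.** A homomorphism $G\to H$ clearly subdivides. Conversely, let $f:G^{1/N}\to H^{1/N}$. For $u\in V(G)$, let $f'(u)=f(u)$ if $f(u)\in V(H)$. Otherwise, let $f'(u)$ be the end of the subdivided edge containing $f(u)$ that lies at even distance from $f(u)$ along that edge.

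For $uv\in E(G)$, the vertices $f'(u)$ and $f'(v)$ are joined by a walk of odd length at most $3N-2$. After backtracking is removed, its length is an odd multiple of $N$, and hence equals $N$. So $f'(u)f'(v)\in E(H)$. ∎

**Groups Acting on Trees.** We use the following standard facts [4]. Let a group act on a tree without exchanging the ends of any edge. Each element either fixes a vertex or is *hyperbolic*, meaning that it acts by a non-zero translation on a unique line, its *axis*. If a subgroup contains a hyperbolic element, then the union of the axes of its hyperbolic elements is a subtree.

If $b$ commutes with a hyperbolic element $a$, then $b$ preserves the axis of $a$ and its direction, and so acts on it by a translation. Thus either $b$ is hyperbolic with the same axis, or $b$ fixes that axis pointwise.

## B Proofs for Section 4

**Proof of Theorem 4.3.** A two-counter machine is a finite automaton whose transitions carry operations $\mathrm{inc}_i,\mathrm{dec}_i,\mathrm{zero}_i$ for $i=1,2$. Counters are non-negative, and $\mathrm{zero}_i$ can be executed only when counter $i$ is $0$. Reachability of the final state from the initial state with empty counters is $\Sigma^0_1$-hard [13]. We may assume that every path from the initial to the final state begins with $\mathrm{zero}_1,\mathrm{zero}_2$.

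*The tiles.* Let $G_0$ be a triangle $m_0m_1m_2$ with two further vertices $s,t$ adjacent to $m_0$. Let $H_0$ have vertices $o,o'$, and a vertex $a_\omega$ for each of the six operations $\omega$. Its edges are $oa_\omega$, $a_\omega o'$ and $o'o$. We regard $m_j$ as lying to the left of $m_{j+1}$ (indices modulo 3), and $o$ as lying below $a_\omega$.

The colour set is $\mathbb F_3^2$. A tile is a pair of $\mathbb F_3$-valued tiles, one for each counter. For counter $i$, the edge $oa_\omega$ has *action* inc, dec or zero if $\omega$ is that operation on counter $i$. All other edges of $H_0$ have action skip.

Write $p,p',h,h'$ for the bottom, top, left and right colours. Over the edges $m_jm_{j+1}$, the tiles are all solutions of the following equations.

| action | equations |
|---|---|
| skip | $p'=p,\quad h=h'=0$ |
| inc | $h=p'-p,\quad h'=p'+p$ |
| dec | $h=p-p',\quad h'=p+p'$ |
| zero | $p'=p,\quad h+h'+p=0$ |

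Over $sm_0$, all four colours are $0$. Over $m_0t$ we have $p=p'=0$, with $h=h'=1$ if the action is zero and $h=h'=0$ otherwise. In every case, one of $p,p'$ together with one of $h,h'$ determines the tile. So the system is deterministic.

*The programs.* We use Example 3.2. The program $P$ looks for a walk spelling a word in $s\,m_0(m_1m_2m_0)^*\,t$. The program $Q$ looks for a walk spelling
$$o\,(a_{\omega_1}o'o)\cdots(a_{\omega_\ell}o'o),$$
where $\omega_1\cdots\omega_\ell$ is read along a path from the initial to the final state of the machine. Tilings pull back, so a solution exists iff some pair of paths spelling such words is tileable.

*One row.* Suppose the first path has $n$ edges over the triangle. Fix a counter and an edge of the second path. Let $p_j,p'_j$ for $0\le j<n$ be the bottom and top colours over these $n$ edges, and put $f=\sum_j p_jz^j$ and $f'=\sum_j p'_jz^j$. Let $h_0,\dots,h_n$ be the vertical colours. The tiles over $sm_0$ and $m_0t$ prescribe $h_0$ and $h_n$. We claim that the row can be tiled iff:

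- skip: $f'=f$;
- inc: $(1-z)f'=(1+z)f$;
- dec: $(1+z)f'=(1-z)f$;
- zero: $f'=f$ and $f(-1)=(-1)^n$.

The case of skip is immediate. For inc, eliminating the $h_j$ gives $p'_j-p_j=p'_{j-1}+p_{j-1}$ for $0\le j\le n$, where coefficients out of range are $0$. This says that $f'-f=z(f'+f)$. The case of dec is symmetric. For zero, the recurrence with $h_0=0$ gives $(-1)^nh_n=f(-1)$, and we need $h_n=1$.

*Tilings give runs.* In a tiling, the first two operations show that neither initial polynomial vanishes at $-1$. All later polynomials are then non-zero. Let the value of a counter be the multiplicity of the root $-1$ of its polynomial. Since $1-z$ does not vanish at $-1$, inc raises this value by one and dec lowers it by one. The action zero requires it to be $0$. Hence $\omega_1\cdots\omega_\ell$ is a valid run.

*Runs give tilings.* Given a valid run, choose an even upper bound $d$ on its counter values and a multiple $n>d$ of $6$. Represent the value $c$ by $(1+z)^c(1-z)^{d-c}$. The conditions for skip, inc and dec clearly hold. For $c=0$ we have $f(-1)=2^d=1=(-1)^n$ in $\mathbb F_3$, as required for zero. ∎

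## C Proofs for Section 5

**Proof of Lemma 5.3.**

(1) The projection of $Y$ to $G_0^{1/N}$ sends horizontal edges to edges and collapses vertical edges. Together with the coordinate $\alpha$, it gives $Z\to (G_0^{1/N})^+\to G_0^{1/N}$. The case of $H_0$ is symmetric.

(2) A tiling is a map of square complexes $G\square H\to X$. It subdivides to a map $\tau:G^{1/N}\square H^{1/N}\to Y$. The edges of $G^{1/N}\times H^{1/N}$ are diagonals of squares, so $w\mapsto(\tau(w),0,0)$ is a homomorphism to $Z$.

(3) Follow the diagonal of the subdivided square.

(4) Call $\alpha+\beta \bmod 2$ the *type* of $(v,\alpha,\beta)$. The two vertices of a given type over $v$ are adjacent. If $vv'$ is an edge of $Y$, then for each type some vertex of that type over $v$ is adjacent to a vertex of the other type over $v'$. The 1-skeleton of $Y$ is connected and has an odd closed walk, so $Z$ is connected. ∎

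## D Proofs for Section 6

Write $Z=Z(\mathcal T)$ and $S_i=T_i^{1/N}$. Let $\tilde Z$ be obtained by applying Definition 5.2 to the universal cover $\tilde Y$. Then $Z=\tilde Z/\Gamma$. By Fact 5.1(1), $\tilde Z$ is the subgraph of $S_1^+\times S_2^+$ induced by the vertices $((x,\alpha),(y,\beta))$ with $(x,y)\in V(\tilde Y)$.

**Lemma D.1.** *Every non-identity element of $\Gamma$ is hyperbolic on $T_1$ or on $T_2$. The map $\tilde Z\to Z$ is a graph covering, and closed walks of length 4 lift to closed walks.*

*Proof.* An element that fixes a vertex in both trees has bounded orbits, so it is the identity by Fact 5.1(1) and (4). Every other element therefore moves each vertex of $\tilde Y$ by at least $N\ge9$. The ends of a walk of length at most 4 in $\tilde Z$ lie over vertices at distance at most 8 in $\tilde Y$. Hence they are equal if they lie in the same orbit. This gives local injectivity and the claim about closed walks. Local surjectivity follows by lifting paths from $Y$ to $\tilde Y$. ∎

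### Majorities

Let a group act on a graph $R$. We say that $R$ *has majorities* if, for every odd $m$, there is an equivariant map $\mu$ with the following properties.

- It assigns a vertex to each multiset of $m$ vertices that are pairwise joined by walks of even length.
- If $u_j$ is adjacent to $u'_j$ for all $j$, then $\mu(u_1,\dots,u_m)$ is adjacent to $\mu(u'_1,\dots,u'_m)$, whenever both are defined.

**Lemma D.2.** *If a group acts on a tree $T$, then $T^+$ has majorities. Moreover, $\tilde Z$ has majorities with respect to $\Gamma$.*

*Proof.* Given $x_1,\dots,x_m\in V(T)$ with $m$ odd, direct each edge towards the side containing most of them. Edges outside their convex hull point towards the hull, and no vertex has two outgoing edges. So all edges point towards a unique vertex $x^*$.

Fix a proper 2-colouring $c:V(T)\to\mathbb Z_2$. If the vertices $(x_j,\alpha_j)$ are pairwise joined by even walks, then $\sigma=c(x_j)+\alpha_j$ does not depend on $j$. Define their majority to be $(x^*,\sigma+c(x^*))$. This does not depend on the choice of $c$, so it is equivariant.

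Suppose that $(x_j,\alpha_j)$ is adjacent to $(x'_j,\alpha'_j)$ for all $j$. The second multiset has value $\sigma+1$, and $x_j\ne x'_j$ is possible only if $c(x_j)=\sigma$. Let $uu'$ be an edge on the path from $x^*$ to $x'^*$, traversed in this direction. The majority changes sides at this edge, so $x_j=u$ and $x'_j=u'$ for some $j$. Hence $c(u)=\sigma$.

Thus every vertex of the path except the last has colour $\sigma$, and the path has length at most 1. If it has length 1, both majorities have second coordinate $0$. If it has length 0, their second coordinates differ. In both cases they are adjacent.

For $\tilde Z$, apply this operation in each of $S_1^+$ and $S_2^+$. Since $\tilde Z$ is an induced subgraph, we only need $(x^*,y^*)\in V(\tilde Y)$. The Boolean majority function of arity $m$ is a composition of ternary majority functions [14]. A vertex of a tree is determined by the side of each edge on which it lies. So the same composition of ternary medians computes both $x^*$ and $y^*$, and Fact 5.1(2) applies. ∎

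### Lifting

Let $G,H$ be as in Theorem 6.1. Let $\tilde G,\tilde H$ be their universal covering trees, with deck groups $F_G,F_H$. Fix proper 2-colourings of both trees, which we call *parity*. A deck transformation is *even* if it preserves parity and *odd* otherwise. Both groups have odd elements, because $G$ and $H$ are not bipartite.

Let $W$ be the component of $\tilde G\times\tilde H$ consisting of the pairs of equal parity. The group
$$\Pi=\{(a,b)\in F_G\times F_H : a,b\text{ are both even or both odd}\}$$
acts on $W$, and $W/\Pi=G\times H$. Its odd elements exchange the two sides of the bipartite graph $W$.

**Lemma D.3.** *There are a graph homomorphism $\varphi:W\to\tilde Z$ and a group homomorphism $\rho:\Pi\to\Gamma$ with $\varphi(\pi w)=\rho(\pi)\varphi(w)$ for all $\pi\in\Pi$ and $w\in V(W)$.*

*Proof.* Consider the composition $W\to G\times H\to Z$. We show that the image of each closed walk of $W$ lifts to a closed walk. By Lemma D.1, replacing an internal vertex of a walk by another common neighbour of its predecessor and successor does not change the endpoint of the lift.

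In a tree, such replacements turn every closed walk into one that oscillates on a single edge. Indeed, root the tree at the start of the walk. As long as the walk reaches depth at least 2, replace a deepest vertex by its grandparent. Then make all vertices of depth 1 equal. Doing this in each coordinate turns a closed walk of $W$ into one that oscillates on an edge, and the lift of such a walk is closed.

Hence the composition has a lift $\varphi$. For $\pi\in\Pi$, the map $\varphi\circ\pi$ is another lift. As $W$ is connected, it equals $\rho(\pi)\circ\varphi$ for a unique $\rho(\pi)\in\Gamma$. Uniqueness makes $\rho$ a homomorphism. ∎

**Lemma D.4.** *Let $\Pi$ act on a graph $R$ that has majorities, and let $\psi:W\to R$ be an equivariant homomorphism. Suppose that $(1,b)$ acts trivially on $R$ for every even $b$. If there is a $\Pi$-invariant homomorphism from $R$ to a graph $K$, then $G\to K$. The same holds with the roles of $G$ and $H$ exchanged.*

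*Proof.* Lift a closed walk of odd length $m$ in $H$ to a walk $(h_j)_{j\in\mathbb Z}$ in $\tilde H$, indexed so that $h_j$ has the parity of $j$. There is an odd $b_0\in F_H$ with $b_0h_j=h_{j+m}$ for all $j$.

For $g\in V(\tilde G)$, consider the vertices $\psi(g,h_j)$ where $j$ has the parity of $g$. They depend only on $j$ modulo $2m$, since $(1,b_0^2)$ acts trivially. So they form a multiset $M(g)$ of size $m$, whose members are pairwise joined by even walks.

If $g$ is adjacent to $g'$, then $\psi(g,h_j)$ is adjacent to $\psi(g',h_{j+1})$. Hence $g\mapsto\mu(M(g))$ is a homomorphism $\tilde G\to R$. Moreover, $M(ag)=(a,1)M(g)$ for even $a$, and $M(ag)=(a,b_0)M(g)$ for odd $a$. The composition $\tilde G\to R\to K$ is therefore $F_G$-invariant, and descends to $G$. ∎

### Proof of Theorem 6.1

Put
$$\Lambda=\rho(\Pi),\qquad A=\{\rho(a,1):a\text{ even}\},\qquad B=\{\rho(1,b):b\text{ even}\}.$$
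The subgroups $A$ and $B$ are normal in $\Lambda$ and commute elementwise. Every element of $\Lambda$ lies in $AB$ or is the image of an odd element of $\Pi$. Call a subgroup *active* on $T_i$ if it contains an element that is hyperbolic on $T_i$.

**Case 1: $A$ or $B$ is trivial.** By symmetry, assume that $B$ is trivial. Lemmas D.2 and D.4, with $R=\tilde Z$, give $G\to Z$.

**Case 2: $A$ and $B$ are active on the same tree.** Say this tree is $T_1$; the case of $T_2$ is identical. We work in $S_1$. By commutation, all hyperbolic elements of $A\cup B$ have the same axis $L$, and $AB$ acts on $L$ by translations. By normality, $\Lambda$ preserves $L$.

The first coordinate of $\varphi$ is an equivariant homomorphism $W\to S_1^+$. So the image of an odd element of $\Pi$ exchanges the two colour classes of $S_1$. It fixes no vertex and reverses no edge, so it acts on $L$ as a translation of odd length.

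Identify $L$ with $\mathbb Z$. Then $\Lambda$ acts on $L$ as the group of translations $m\mathbb Z$, for some odd $m>0$. The invariant map $L\to G_0^{1/N}$ gives a closed walk of length $m$, so $m\ge3N$.

Send each vertex of the tree $S_1^+$ to $j+d \bmod m$, where $j$ is the nearest vertex of $L$ and $d$ is the distance to it. This is a $\Lambda$-invariant homomorphism to $C_m$. It follows that $G\times H=W/\Pi\to C_m\to C_{3N}$. Odd cycles are multiplicative [9], so $G$ or $H$ maps to $C_{3N}$.

**Case 3: neither of the above.** By Lemma D.1, each of $A$ and $B$ is active on some tree. After exchanging $G$ and $H$ if necessary, $A$ is active only on $T_1$ and $B$ only on $T_2$. Let $T_A\subseteq T_1$ and $T_B\subseteq T_2$ be the unions of the axes of their hyperbolic elements. These are $\Lambda$-invariant subtrees. By commutation, $B$ fixes $T_A$ pointwise and $A$ fixes $T_B$ pointwise.

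*Claim. $T_A\square T_B\subseteq\tilde X$.*

Let $e$ be an edge on the axis of $a\in A$, and let $e'$ be an edge on the axis of $b\in B$. Take a vertex $(x,y)$ of $\tilde X$ and consider its translates $a^ib^j(x,y)$. Since $b$ fixes $e$, the first coordinate lies on the same side of $e$ as $a^ix$. Both sides occur as $i\to\pm\infty$. Likewise, the side of $e'$ on which the second coordinate lies depends only on $j$, and both sides occur. So $\tilde X$ meets all four quadrants, and it contains $e\square e'$ by Fact 5.1(3). This proves the claim.

The colours of the edges of $\tilde X$ now give a tiling of $(T_A,T_B)$. Let $G'=T_A/\Lambda$ and $H'=T_B/\Lambda$, where two orbits are adjacent if they have adjacent representatives. These are graphs over $G_0$ and $H_0$. A homomorphism from a finite tree to $G'$ lifts to $T_A$ one edge at a time, and likewise for $H'$. Hence $(G',H')$ is locally tileable.

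Let $R=(T_A^{1/N})^+$. For $x\in V(S_1)$, let $\bar x$ be the nearest vertex of $T_A^{1/N}$. The map
$$(x,\alpha)\mapsto\big(\bar x,\ \alpha+\operatorname{dist}(x,\bar x)\bmod 2\big)$$
is a $\Lambda$-equivariant homomorphism $S_1^+\to R$. Composing it with the first coordinate of $\varphi$ gives an equivariant homomorphism $W\to R$. The group $B$ acts trivially on $R$, and there is an invariant homomorphism
$$R\to\big((G')^{1/N}\big)^+\to(G')^{1/N}.$$
Lemmas D.2 and D.4 give $G\to(G')^{1/N}$. Symmetrically, $H\to(H')^{1/N}$. Since $G$ and $H$ are finite, we may replace $G'$ and $H'$ by finite subgraphs. ∎

## E Proofs for Section 7

Let $\mathcal T$ be a deterministic tile system over $(G_0,H_0)$. Number the vertices of the disjoint union $G_0\sqcup H_0$ as $1,\dots,k$.

### Encoding labels

For $1\le i\le k$, let $J_i$ be the complete join of $K_{2k+i}$ with a triangle-free graph of chromatic number $2(k-i)+2$, for instance a Mycielski graph. Then $J_i$ has clique number $2k+i+2$ and chromatic number $4k-i+2$. Hence $J_i\to J_j$ only if $i=j$. Designate two vertices of $K_{2k+i}$ as the *ports* of $J_i$.

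For a graph $U$ over $G_0\sqcup H_0$, define $\Theta(U)$ as follows. Replace each vertex with label $i$ by a copy of $J_i$, whose edges we call *inner edges*. For each edge $uv$ of $U$, join both ports of the copy for $u$ to both ports of the copy for $v$. We call these edges *links*. Every edge of $\Theta(U)$ lies in a triangle.

**Lemma E.1.** *$\Theta(U)\to\Theta(U')$ as unlabelled graphs iff $U\to U'$ as labelled graphs.*

*Proof.* The direction from right to left is clear. For the converse, note that a clique containing a link consists of ports of copies with distinct labels, so it has at most $2k$ vertices. Each inner edge lies in a larger clique. A homomorphism therefore sends inner edges to inner edges.

As $J_i$ is connected, each copy of $J_i$ is mapped into a single copy, which must again be a copy of $J_i$. The ends of a link lie in copies with different labels, so links are mapped to links. This gives $U\to U'$. ∎

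### Proof of Theorem 7.1

*Construction.* Compute the duals $D_P,D_Q$ by Proposition 3.3, and put
$$D=\Theta(D_P)\sqcup\Theta(D_Q)\sqcup K_3 .$$
Let $G_1$ and $H_1$ be obtained from $\Theta(G_0)\sqcup D$ and $\Theta(H_0)\sqcup D$, respectively, by adding as few edges as possible to make them connected. The added edges are bridges.

Define a tile system $\mathcal T_1$ over $(G_1,H_1)$, with the colours of $\mathcal T$. For edges $e$ of $\Theta(G_0)$ and $e'$ of $\Theta(H_0)$, the tiles over $(e,e')$ are as follows.

| $e$ | $e'$ | tiles |
|---|---|---|
| link | link | those of $\mathcal T$ over the corresponding edges |
| link | inner | horizontal sides equal, vertical sides $0$ |
| inner | link | vertical sides equal, horizontal sides $0$ |
| inner | inner | all sides $0$ |

In addition, for each edge $e$ of $D$ there is one tile over $(e,e)$, with all sides $0$. There are no other tiles. The system $\mathcal T_1$ is deterministic.

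Let $K=Z(\mathcal T_1)$. By Lemma 5.3, $K$ is connected and $K\to G_1^{1/N}\to C_N$. Lemma 5.3(3), applied to the tiles over the pairs $(e,e)$, gives
$$D^{1/N}\to K. \tag{$*$}$$
In particular, $C_{3N}\to K$.

*From 1 to 2.* Suppose that $(U,U')$ is a solution. Its tiling induces a tiling of $(\Theta(U),\Theta(U'))$: sides along links inherit their colours, and sides along inner edges get colour $0$. By Lemma 5.3(2),
$$\Theta(U)^{1/N}\times\Theta(U')^{1/N}\to K .$$

Suppose that $\Theta(U)^{1/N}\to K$. Then $\Theta(U)\to H_1$ by Lemmas 5.3(1) and 2.1. Every edge of $\Theta(U)$ lies in a triangle, so the image contains no bridge. Also, $\Theta(U)$ is connected and does not map to $K_3$. Hence $\Theta(U)\to\Theta(H_0\sqcup D_P\sqcup D_Q)$.

The labels of $U$ lie in $G_0$, so Lemma E.1 gives $U\to D_P$. This contradicts Proposition 3.3, because $P$ accepts $U$. Symmetrically, using $G_1$ and $D_Q$, we get $\Theta(U')^{1/N}\not\to K$. So $K$ is not multiplicative.

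*From 2 to 1.* Suppose that $G\times H\to K$, while $G\not\to K$ and $H\not\to K$. We construct a solution. Passing to components, we may assume that $G$ and $H$ are connected. They are not bipartite, since $K$ has an edge.

Apply Theorem 6.1 to $\mathcal T_1$. Its first two alternatives are excluded, because $C_{3N}\to K$. So we may assume that $G\to(G')^{1/N}$ and $H\to(H')^{1/N}$ for a locally tileable pair $(G',H')$ over $(G_1,H_1)$. Both $G'$ and $H'$ are non-bipartite, and we may delete their isolated vertices.

For every edge of $G'$ and every edge of $H'$ there is a tile over their labels. If some edge of $G'$ did not lie over an edge of $\Theta(G_0)$, then all edges of $H'$ would lie over a single edge of $D$, and $H'$ would be bipartite. Hence $G'$ lies over $\Theta(G_0)$. Symmetrically, $H'$ lies over $\Theta(H_0)$.

Contract each component formed by the inner edges of $G'$ to a single vertex. This gives a graph $G''$ over $G_0$. Sending each vertex to its component, together with the vertex of $J_i$ named by its label, gives $G'\to\Theta(G'')$.

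If $P$ did not accept $G''$, then $G''\to D_P$ by Proposition 3.3. This would give $G'\to D$, and hence $G\to K$ by $(*)$. So $P$ accepts $G''$, and therefore accepts a finite labelled tree $U\to G''$. Likewise, $Q$ accepts a finite labelled tree $U'$ that maps to the contraction $H''$ of $H'$.

Expand $U$ to a tree $\hat U\to G'$ as follows. Replace each vertex by a copy of a spanning tree of the corresponding component of inner edges. Replace each edge by a copy of one link of $G'$ between the two components. Expand $U'$ to a tree $\hat U'\to H'$ in the same way. By local tileability, $(\hat U,\hat U')$ has a $\mathcal T_1$-tiling.

For a link $e$ of $\hat U$, the colour of the side $(e,y)$ does not change as $y$ moves along an inner edge of $\hat U'$. The symmetric statement holds for links of $\hat U'$. These colours therefore descend to the sides of $(U,U')$, and the tiles over pairs of links show that they form a $\mathcal T$-tiling. Thus $(U,U')$ is a solution. ∎
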